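\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[left=2cm,right=2cm,top=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{Null-controllability of $m$ coupled three-dimensional Stokes and Navier-Stokes systems by one scalar control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
Takahashi, de Teresa and Wu-Zhang proved that a cascade of $m$ Stokes systems in dimension $N$ is null-controllable by $N-1$ scalar controls. We show that in dimension three one scalar control, with a prescribed direction, is enough for an open and dense set of smooth domains. The control may act on any set of positive measure, and its cost has the optimal order $e^{C/T}$. The result is new even for a single Stokes system, and it cannot hold in all domains. The proof combines a resolvent estimate, which comes from the polarization of waves reflected by the boundary, with a Carleman estimate. For the cascade of Navier-Stokes systems, we obtain local null-controllability by one scalar control in every smooth domain.
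\end{abstract}

\section{Introduction}

How many components of a distributed force are needed to control a viscous fluid? For the Stokes system in dimension $N$, Coron and Guerrero \cite{CG} showed that $N-1$ components give null-controllability. The optimal cost $e^{C/T}$ was obtained in \cite{CSL} with $N$ components and in \cite{CFS} with $N-1$. Takahashi, de Teresa and Wu-Zhang \cite{TTW} controlled a cascade of $m$ Stokes systems by $N-1$ scalar controls, at a cost $e^{C/T^{28}}$. In the absence of first order couplings, a Kalman condition characterizes null-controllability: see \cite{TTW2} for $N-1$ components, and \cite{LBT} for $N$ components with measurable control sets and the optimal cost.

Much less is known about one component in dimension three. Lions and Zuazua \cite{LZ} proved that an axial force gives \emph{approximate} controllability of the Stokes system in cylinders with a generic cross-section, and that this fails in circular cylinders; see also \cite{DF}. To our knowledge, no null-controllability result was available for the linear system with no-slip conditions in a bounded domain. For a single Navier-Stokes system the convective term can replace the missing components. This was shown locally by Coron and Lissy \cite{CL}, and very recently globally in \cite{LLWZ,HLZ,HLZZ}. These arguments do not apply to the linear system, which is our main concern.

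Let $\Omega\subset\R^N$ ($N=2,3$) be a bounded connected open set, with $C^\infty$ boundary $\Gamma$ and outward normal $n$. Let $\omega\subset\Omega$ be a measurable set of positive measure, $Q=\Omega\times(0,T)$ and $\Sigma=\Gamma\times(0,T)$. For $m\ge1$ and $1\le i\le m$ we consider
\begin{equation}\label{sys}
\begin{cases}
\displaystyle\partial_ty^{(i)}-\nu_i\Delta y^{(i)}+\varepsilon(y^{(i)}\cdot\nabla)y^{(i)}+\nabla p^{(i)}
=\sum_{j=1}^m(B_{i,j}\cdot\nabla+a_{i,j})y^{(j)}+\sum_{k=1}^\ell d_{i,k}v^{(k)}1_\omega&\text{in }Q,\\
\nabla\cdot y^{(i)}=0&\text{in }Q,\\
y^{(i)}=0&\text{on }\Sigma,\\
y^{(i)}(\cdot,0)=y_0^{(i)}&\text{in }\Omega.
\end{cases}
\end{equation}
Here $\varepsilon\in\{0,1\}$, $\nu=\operatorname{diag}(\nu_i)$ with $\nu_i>0$, $B_{i,j}\in\R^N$, and $A=(a_{i,j})$, $D=(d_{i,k})$ are real matrices. The controls $v^{(k)}$ take their values in a fixed subspace $E$ of $\R^N$, so there are $\ell\dim E$ scalar controls. The cascade hypothesis of \cite{TTW} reads
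\begin{equation}\label{casc}
a_{i,i-1}\ne0\ \ (i\ge2),\quad a_{i,j}=0\ \ (i\ge j+2),\quad B_{i,j}=0\ \ (i\ge j+1),\quad \ell=1,\quad D=(1,0,\dots,0)^\top.
\end{equation}
As usual, $H$ and $V$ are the closures in $L^2(\Omega)^N$ and $H^1_0(\Omega)^N$ of the divergence-free test fields. We set $\mathcal H=H^m$ and $\mathcal V=V^m$.

The domains diffeomorphic to a given smooth domain $\Omega_0$ are described by the embeddings $\overline{\Omega_0}\to\R^3$, which form a Baire space for the $C^\infty$ topology. We call a set of domains open, dense or residual if it is so in this space for every $\Omega_0$. We can now state the main theorem.

\begin{theorem}\label{T1}
Let $N=3$, $\varepsilon=0$ and $E=\R e$, where $e$ is a unit vector. There is a residual set $\mathcal G$ of domains, depending only on $e$, and for each choice of $m,\nu,A,B$ an open and dense set of domains $\mathcal O\supset\mathcal G$, with the following property. Assume \eqref{casc}, $\Omega\in\mathcal O$ and $|\omega|>0$. Then there is $C>0$ such that, for all $T>0$ and $y_0\in\mathcal H$, some control $v\in L^2(\omega\times(0,T);E)$ satisfies
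\begin{equation}\label{concl}
y(\cdot,T)=0\quad\text{in }\Omega,\qquad\|v\|_{L^2(\omega\times(0,T))}\le Ce^{C/T}\|y_0\|_{\mathcal H}.
\end{equation}
\end{theorem}

\begin{remark}
Some restriction on $\Omega$ is necessary, as in \cite{LZ}. Suppose that $\Omega$ is invariant under the rotations about an axis parallel to $e$. Then the Stokes operator has purely azimuthal eigenfunctions, and for $B=0$ the control does not act on these modes. We do not characterize the exceptional domains.

The order $e^{C/T}$ is optimal as soon as $\omega$ misses a ball of $\Omega$. Indeed, consider the system \eqref{adj} below on $\R^3$, without pressure or divergence constraint, with a smooth datum compactly supported in this ball. Cut off the solution and take its curl. The result vanishes on $\omega$ and solves \eqref{adj} up to an error $O(e^{-c/t})$.
\end{remark}

The same proof covers the Kalman condition
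\begin{equation}\label{kal}
B=0,\qquad\operatorname{rank}\big[D\,|\,(\gamma\nu-A)D\,|\cdots|\,(\gamma\nu-A)^{m-1}D\big]=m\quad\text{for every Stokes eigenvalue }\gamma,
\end{equation}
and it improves the results of \cite{TTW,TTW2} in arbitrary smooth domains.

\begin{theorem}\label{T2}
Let $\varepsilon=0$ and $|\omega|>0$, and assume \eqref{casc} or \eqref{kal}. Suppose that
\begin{equation}\label{cases}
\dim E=N-1,\qquad\text{or}\qquad N=3,\ \ E=\R e\ \text{ and }\ \Omega\in\mathcal O.
\end{equation}
Then there is $C>0$ such that, for all $T>0$ and $y_0\in\mathcal H$, some $v\in L^2(\omega\times(0,T);E^\ell)$ satisfies \eqref{concl}.
\end{theorem}

When $B=0$, condition \eqref{kal} is necessary even for $E=\R^N$, as one sees by projecting on an eigenfunction. Hence, for $B=0$ and in a generic domain, restricting the forces to one direction never destroys null-controllability. For the nonlinear system no condition on the domain is needed.

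\begin{theorem}\label{T3}
Let $N=3$, $\varepsilon=1$, $E=\R e$, and assume \eqref{casc}. Let $\Omega$ be any smooth bounded domain and $\omega$ a nonempty open subset. There is $C>0$ such that, if $T\in(0,1]$ and $\|y_0\|_{\mathcal V}\le e^{-C/T}$, then for some $v\in L^\infty(\omega\times(0,T);E)$ system \eqref{sys} has a strong solution with $y(\cdot,T)=0$.
\end{theorem}

After reversing time, the adjoint of the linear system is
\begin{equation}\label{adj}
\partial_t\varphi-\nu\Delta\varphi+(B^*\cdot\nabla)\varphi-A^*\varphi+\nu\nabla\pi=0,\quad\nabla\cdot\varphi=0\ \text{ in }Q,\qquad\varphi=0\ \text{ on }\Sigma,\qquad\varphi(0)=\varphi_0,
\end{equation}
where $A^*=A^\top$ and $B^*_{i,j}=B_{j,i}$. Let $\varphi_E$ be the family of the orthogonal projections of the $\varphi^{(i)}$ on $E$. By duality, Theorems \ref{T1} and \ref{T2} amount to
\begin{equation}\label{obs}
\|\varphi(T)\|_{\mathcal H}\le Ce^{C/T}\|D^\top\varphi_E\|_{L^2(\omega\times(0,T))}.
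\end{equation}

In \cite{CG,TTW}, the divergence condition gives $\varphi$ from $\varphi_E$ at each time. With one component this is impossible, since the fields $\operatorname{curl}(\psi e)$ are not seen. We turn instead to the associated wave system. An unseen wave is polarized orthogonally to $e$, and we show that in a generic domain no wave keeps this polarization through its reflections. Polarization arguments were used in thermoelasticity in \cite{LeZ,BL}. Semiclassical measures at a boundary go back to \cite{GL}, and were studied for the Stokes system in \cite{Sun}. The main new point is that the boundary trace of an unseen wave propagates along the level curves of $x\cdot e$ on $\Gamma$. Unseen eigenfunctions are excluded by free boundary regularity, an idea used for non-scattering media in \cite{CV}.

We return to the parabolic system by a transmutation, in the spirit of \cite{Mi}. As in \cite{CG}, we remove the pressure by applying the Laplacian, and as in \cite{CSL} we treat low and high tangential frequencies separately. Measurable sets are reached through analyticity, as in \cite{AEWZ}. The proof of Theorem \ref{T3} adapts to cascades the oscillatory construction given for one equation in \cite[Section 3.1]{HLZZ}; see also \cite{LLWZ}.

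Section \ref{S2} collects the tools and defines $\mathcal G$. The resolvent estimate is proved in Section \ref{S3} and the Carleman estimate in Section \ref{S4}. The three theorems are deduced in Section \ref{S5}.

\section{Preliminaries}\label{S2}

It suffices to consider $T\le1$. The constants $C$ do not depend on $T$, and $\|\cdot\|$ is the norm of $L^2(\Omega)$. Spaces are complexified when needed. After a rotation, $e=e_3$; we call this direction vertical and write $\varphi_3=(\varphi_3^{(i)})_{i}$.

\subsection{The adjoint operator}

Let $\mathcal A_0$ be the Stokes operator, acting on each of the $m$ fields. Since $(b\cdot\nabla)V\subset H$ for $b\in\R^N$, the solution of \eqref{adj} is $e^{-tL}\varphi_0$, where
\[
L=\nu\mathcal A_0+(B^*\cdot\nabla)-A^*,\qquad\mathcal D(L)=\mathcal V\cap H^2(\Omega)^{Nm}.
\]
We also use the differential operator $M=-\nu\Delta+(B^*\cdot\nabla)-A^*$, which acts separately on each Cartesian component. For $\varphi\in\mathcal D(L)$, write $\mathcal A_0\varphi=-\Delta\varphi+\nabla\pi$ with $\int_\Gamma\pi=0$. The field $\partial_n\varphi$ is tangent to $\Gamma$, and Green's formula gives
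\begin{equation}\label{press}
\int_\Omega\nabla\pi\cdot\nabla\theta=\int_\Gamma\partial_n\varphi\cdot\nabla\theta\quad(\theta\in C^\infty(\overline\Omega)),\qquad\text{that is,}\qquad\Delta\pi=0,\quad\partial_n\pi=-\dv_\Gamma\partial_n\varphi.
\end{equation}
In particular $\Delta L=M\Delta$.

Fix $c$ so large that $L+c$ is coercive. By Stokes regularity, $\|\varphi\|_{H^{2j}}\le C_j\|(L+c)^j\varphi\|$ on $\mathcal D(L^j)$. The semigroup is analytic, so it has maximal $L^2$ regularity and
\begin{equation}\label{anal}
\|L^je^{-tL}\varphi_0\|\le C^{j+1}j!\,t^{-j}\|\varphi_0\|\qquad(j\ge0,\ 0<t\le2).
\end{equation}

The wave system $W''+LW=0$ is a bounded perturbation of $W''+\nu\mathcal A_0W=0$ in $\mathcal V\times\mathcal H$. Its energy satisfies
\begin{equation}\label{energy}
|\mathsf E'|\le2\kappa_0\mathsf E,\qquad\mathsf E=\|W'\|^2+\|\nu^{1/2}\nabla W\|^2+\|W\|^2,
\end{equation}
where $\kappa_0$ depends only on $\nu,A,B$. We write $\mathcal C(s)\psi$ for the solution with data $(\psi,0)$. The operators $\mathcal C(s)$ commute with $L$. They are bounded on $\mathcal D(L)$, hence on $\mathcal H$ and on every $\mathcal D(L^j)$, locally uniformly in $s$.

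\subsection{The weights and two classical estimates}

Fix a ball $\omega_0\Subset\Omega$ with $|\omega\cap\omega_0|>0$. By \cite{FI}, there is $\eta^0\in C^\infty(\overline\Omega;[0,1])$, positive in $\Omega$, zero on $\Gamma$, with all its critical points in $\omega_0$. For $\lambda,\beta\ge1$ set
\[
\tau(t)=\frac{\beta T}{t(T-t)},\qquad\alpha(x)=e^{2\lambda}-e^{\lambda\eta^0(x)},\qquad\rho(t)=e^{-(e^{2\lambda}-1)\tau(t)}.
\]
Then $\rho\le e^{-\tau\alpha}$, with equality on $\Sigma$. Moreover $\tau\ge\beta$, $|\tau'|\le\tau^2/\beta$ and $|\tau''|\le C\tau^3/\beta^2$. We need the estimate of \cite{FI} with its boundary terms kept.

\begin{lemma}\label{LFI}
There are $\lambda$ and $C$ such that, for $\beta\ge C$, every $u\in C^\infty(\overline Q)^m$ with $\partial_tu+Mu=0$ satisfies
\[
\iint_Q\tau^3e^{-2\tau\alpha}|u|^2+\iint_\Sigma\tau^3\rho^2|u|^2\le C\iint_{\omega_0\times(0,T)}\tau^3e^{-2\tau\alpha}|u|^2+C\iint_\Sigma\big(\tau\rho^2|\nabla_\Gamma u|^2+\tau^{-1}|\partial_t(\rho u)|^2\big).
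\]
\end{lemma}

\begin{proof}
Take $u$ real and put $\phi=-\tau\alpha$, $w=e^\phi u^{(i)}$. Then $e^\phi(\nu_i^{-1}\partial_t-\Delta)u^{(i)}+(\Delta\phi)w$ is the sum of
\[
-\Delta w-|\nabla\phi|^2w-\nu_i^{-1}(\partial_t\phi)w\qquad\text{and}\qquad\nu_i^{-1}\partial_tw+2\nabla\phi\cdot\nabla w+2(\Delta\phi)w .
\]
Integrate their product by parts. The interior terms are those of \cite{FI}. For $\lambda$ and then $\beta$ large, they control $\iint_Q(\tau^3w^2+\tau|\nabla w|^2)$ up to the local term. On $\Sigma$ we have $\nabla\phi=-kn$, with $k$ comparable to $\tau$, and the boundary integrand is
\[
k|\partial_nw|^2+k^3w^2-k|\nabla_\Gamma w|^2-\nu_i^{-1}\partial_nw\,\partial_tw+O(\tau)|w\,\partial_nw|+O(\tau^3/\beta)w^2 .
\]
Apply Young's inequality, sum over $i$, and absorb the lower order terms of $M$.
\end{proof}

The second tool is the propagation of smallness from measurable sets \cite{Ve}; see also \cite{AEWZ}. The form with derivatives follows from the case $\gamma=0$ by the two-constants theorem and Cauchy's inequalities.

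\begin{lemma}\label{LV}
Let $U\subset\R^d$ be open and connected, $K\subset U$ compact, $F\subset K$ of positive measure, and $R>0$. There are $C>0$ and $\vartheta\in(0,1)$ with the following property. If $|\partial^\gamma f|\le\mathsf MR^{|\gamma|}\gamma!$ in $U$ for all $\gamma$, then $|\partial^\gamma f|\le C^{|\gamma|+1}\gamma!\,\mathsf M^{1-\vartheta}\|f\|_{L^2(F)}^\vartheta$ in $K$ for all $\gamma$.
\end{lemma}

\subsection{Generic domains}

Let $N=3$. The field $X=e\times n$ is tangent to the level curves of $x_3$ on $\Gamma$. It vanishes on $\mathcal K=\{x\in\Gamma:n(x)=\pm e\}$. We define $\mathcal G$ as the set of smooth domains with the following properties.
\begin{itemize}
\item[(G1)] At each point of $\Gamma\setminus\mathcal K$, one of the derivatives $Xn_3$, $X^2n_3$, $X^3n_3$ is nonzero.
\item[(G2)] Let $k\ge1$ and let $Z\subset(\R^3\times S^2)^k$ be semialgebraic over $\mathbb Q$. The set of $k$-tuples of distinct points $x^j\in\Gamma$ with $(x^j,n(x^j))_j\in Z$ is at most countable if $\operatorname{codim}Z\ge2k$, and empty if $\operatorname{codim}Z>2k$.
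\item[(G3)] Whatever $m,\nu,A,B$, no eigenfunction of $L$ satisfies $\varphi_3=0$ in $\Omega$.
\end{itemize}
By (G2), $\mathcal K$ is at most countable.

\begin{proposition}\label{Pgen}
The set $\mathcal G$ is residual.
\end{proposition}

\begin{proof}
Near a point outside $\mathcal K$, after a rotation about $e$, $\Gamma$ is a graph $x_1=\gamma(x_2,x_3)$ and $X$ is a nonzero multiple of $\partial_2$. Then $X^jn_3$ is a nonzero multiple of $\partial_2^j\partial_3\gamma$, plus a function of $\partial_2^{j+1}\gamma$ and of lower derivatives. So (G1) fails on a set of $4$-jets of codimension $3$. For (G2), there are countably many sets $Z$, each a finite union of submanifolds, and the map sending an immersive $1$-jet to $(x,n)$ is a submersion. The jet and multijet transversality theorems \cite[Chapter II, \S4]{GG} show that (G1) and (G2) hold on a residual set.

For (G3) we use the following theorem of Kinderlehrer and Nirenberg \cite{KN}. Suppose that, near a point $x^0$ of a $C^1$ boundary, a real function $\psi$ is $C^2$ up to the boundary and has zero Cauchy data. If $\Delta\psi=a$, with $a\in C^{k,1/2}$, $k\ge1$ and $a(x^0)\ne0$, then the boundary is $C^{k+1,1/2}$ near $x^0$.

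Let $\mathcal F_j$ be the set of $C^3$ domains in which $L\varphi=\lambda\varphi$, $\varphi_3=0$, $\|\varphi\|=1$ has a solution for some data with $m,\nu_i^{\pm1},|A|,|B|,|\lambda|\le j$. By the Schauder estimates for the Stokes system, such eigenfunctions are bounded in $C^{2,1/2}$ along a $C^3$-convergent sequence of domains. Thus $\mathcal F_j$ is closed. It remains to show that it contains no nonempty open set of smooth domains.

Otherwise there are $k\ge3$ and a smooth $\Omega$ satisfying (G1), (G2) such that $\mathcal F_j$, being closed, contains all domains $C^k$-close to $\Omega$. The points where $0<|n_3|<1$ are dense in $\Gamma$. Take a finite set $S$ of them. Near each $x^0\in S$, displace $\Gamma$ normally by a small multiple of $|x-x^0|^{k+1/2}$, suitably cut off. We get $\Omega'\in\mathcal F_j$ of class $C^{k,1/2}$, smooth off $S$, and not $C^{k+1}$ at any point of $S$. Its eigenfunction $\varphi$ belongs to $C^{k,1/2}(\overline{\Omega'})$ and is smooth off $S$. We claim that $\partial_n\varphi=0$ on $S$.

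Near $x^0\in S$ we may write $\Omega'=\{x_1>\gamma(x_2,x_3)\}$. The function $\psi=\int_\gamma^{x_1}\varphi_2\,dx_1$ is $C^{k,1/2}$, has zero Cauchy data, and satisfies $\varphi=(-\partial_2\psi,\partial_1\psi,0)$. The third component of the equation gives $\partial_3\pi=0$. As $n_3(x^0)\ne0$, the function $\nu\pi$ is harmonic in $(x_1,x_2)$ on a full neighborhood of $x^0$. Let $\widetilde\pi$ be its conjugate. The first two components of the equation give
\[
(M-\lambda)\psi=\widetilde\pi(x_1,x_2)+g(x_3)
\]
for some function $g$. Restricting this identity to a nearby plane $x_2=\text{const}$ that avoids $x^0$, we see that $g$ is smooth.

Now $\partial_3\psi$ vanishes on the boundary and $(M-\lambda)\partial_3\psi=g'$, so $\partial_3\psi\in C^{k,1/2}$ by the Schauder estimates. Hence $\nabla\psi$, and therefore $\Delta\psi$, is $C^{k,1/2}$. The theorem of \cite{KN}, applied to the real and imaginary parts of each $\psi^{(i)}$, forces $\Delta\psi(x^0)=0$. Since $\nabla^2\psi=(\Delta\psi)\,n\otimes n$ on the boundary, the claim follows.

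Let $S$ become dense while $\Omega'\to\Omega$. In the limit we get a normalized eigenfunction in $\Omega$ with $\partial_n\varphi=0$ on $\Gamma$. By \eqref{press}, $\pi=0$. So the extension of $\varphi$ by zero is a compactly supported solution of $(M-\lambda)\varphi=0$ in $\R^3$. Its Fourier transform is entire and vanishes for large real frequencies. Thus $\varphi=0$, a contradiction.
\end{proof}

\section{The resolvent estimate for the adjoint system}\label{S3}

In this section $N=3$, and $\nu,A,B$ are arbitrary.

\begin{theorem}\label{Tres}
Each $\Omega\in\mathcal G$ has a neighborhood such that, in all its domains and with one constant $C$,
\begin{equation}\label{res}
(1+|z|)\|\varphi\|+\|\varphi\|_{H^1}\le C\|(L-z^2)\varphi\|+C(1+|z|)^3\|\varphi_3\|_{H^2}\qquad(\varphi\in\mathcal D(L),\ |\operatorname{Im}z|\le\kappa_0+1).
\end{equation}
\end{theorem}

We define $\mathcal O$ as the interior of the set of domains in which \eqref{res} holds for some $C$. By the theorem it contains $\mathcal G$, so it is dense.

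The proof uses the standard semiclassical calculus \cite{Zw} and the following facts on harmonic functions \cite[Chapter 7]{Ta}. The Dirichlet-to-Neumann map $\Lambda$ is a classical pseudodifferential operator with principal symbol $|\eta|$. For a harmonic function and $s\ge0$, the $H^s(\Omega)$ norm is equivalent to the $H^{s-1/2}(\Gamma)$ norm of the trace. In coordinates where $\Omega=\{r>0\}$, the map from the trace to the gradient at depth $r$ is a bounded family of pseudodifferential operators of order one. We identify covectors $\eta$ of $\Gamma$ with tangent vectors in $\R^3$.

\begin{proof}
By the energy identity, it is enough to bound $(1+|z|)\|\varphi\|$. If this fails, there are sequences $\Omega_k\to\Omega$, $z_k$ and $\varphi_k$ such that, omitting the index,
\[
\|\varphi\|=1,\qquad\|(L-z^2)\varphi\|=o(1+|z|),\qquad\|\varphi_3\|_{H^2}=o((1+|z|)^{-2}).
\]
We extract subsequences freely. If $z$ is bounded, then $\varphi$ is bounded in $H^2$ and its limit contradicts (G3). So we may assume $\operatorname{Re}z\to+\infty$. The plan is as follows.
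\begin{itemize}
\item Steps 1 and 2 introduce the semiclassical measures and their propagation.
\item Step 3 uses the smallness of $\varphi_3$ to describe the boundary measure.
\item Steps 4 and 5 derive a contradiction from (G1) and (G2).
\end{itemize}
We write these steps for $\Omega_k=\Omega$ and remove this restriction in Step 6.

\medskip\noindent\textbf{Step 1.} Choose a value $\nu_*$ of the viscosities such that $w=(\varphi^{(i)})_{\nu_i=\nu_*}$ has a norm bounded away from zero, and put $h=\sqrt{\nu_*}/\operatorname{Re}z$. By Stokes regularity, $\varphi$ is bounded in the semiclassical space $H^2_h(\Omega)$. Let $\pi$ be the pressure of $w$, and set $p=h\pi$, $g=h\partial_nw$. Then
\begin{equation}\label{semi}
-h^2\Delta w-w+h\nabla p=hF,\qquad F^{(i)}=f^{(i)}+\sum_{j=1}^m(c_{i,j}+hb_{i,j}\cdot\nabla)\varphi^{(j)},\qquad\|f\|\to0,
\end{equation}
with bounded constants $c_{i,j}$ and $b_{i,j}$. Since $\|\varphi_3\|_{H^2}=o(h^2)$,
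\begin{equation}\label{third}
\|\partial_3p-f_3\|=o(h),\qquad\|g_3\|_{L^2(\Gamma)}=o(h).
\end{equation}
By \eqref{press}, $p|_\Gamma=-\Lambda^{-1}\dv_\Gamma g$, so $\|p\|_{H^{1/2}(\Omega)}\le C\|g\|_{L^2(\Gamma)}$.

Multiply \eqref{semi} by $(Y\cdot\nabla)\overline w$, where $Y$ is a smooth real field. The pressure gives no boundary term, because $g\cdot n=0$. With summation over $j$ and $l$, we get
\begin{equation}\label{rel}
\int_\Gamma(Y\cdot n)|g|^2=\operatorname{Re}\int_\Omega\Big(2h^2\partial_jY_l\,\partial_jw\cdot\partial_l\overline w+(|w|^2-|h\nabla w|^2)\dv Y-2hp\,\partial_jY_l\,\partial_l\overline w_j-2hF\cdot(Y\cdot\nabla)\overline w\Big).
\end{equation}
Taking $Y=n$ on $\Gamma$ yields $\|g\|_{L^2(\Gamma)}^2\le C+C\|g\|_{L^2(\Gamma)}$. So $g$ is bounded in $L^2(\Gamma)$, and $p$ is precompact in $L^2(\Omega)$.

We also have
\begin{equation}\label{gradp}
\|h\nabla p\|\to0.
\end{equation}
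To see this, split $w=w^\flat+w^\sharp$ with the spectral projector of $h^2\mathcal A_0$ on $[0,4]$, and split $g$ accordingly. From $(h^2\mathcal A_0-1)w=O(h)$ we get $\|w^\sharp\|_{H^2}=O(h^{-1})$. So $g^\sharp$ is bounded in $H^{1/2}(\Gamma)$. Then $g^\flat$ is $O(1)$ in $L^2(\Gamma)$ and $O(h^{-2})$ in $H^{3/2}(\Gamma)$. By interpolation, $\|\nabla p\|\le C\|g\|_{H^{1/2}(\Gamma)}=O(h^{-2/3})$.

Extend $w$ by zero and let $\mu$ be the trace of its semiclassical measure on $\R^3\times\R^3$. The extensions of $w$ and $h\nabla w$ are bounded in $H_h^{1/4}(\R^3)$, so they lose no mass at $|\xi|=\infty$. In particular $\mu\ne0$. Since $(h^2\Delta+1)w\to0$ in $H_h^{-1}(\R^3)$, $\mu$ is supported in $\overline\Omega\times S^2$.

For the same reason, the measures of the $\varphi^{(j)}$ with $\nu_j\ne\nu_*$ are supported on other spheres. Hence the joint measure of $F$ and $w$ is bounded by $C\mu$. As $h\nabla w\rightharpoonup0$, the pressure term in \eqref{rel} tends to zero, and
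\begin{equation}\label{stress}
\Big|\int\xi_j\xi_l\,\partial_jY_l\,d\mu\Big|\le C\|Y\|_{L^\infty}.
\end{equation}

Let $\mathcal S\subset T^*\Gamma$ be the support of the semiclassical measure of $g$, and set
\[
\mathcal Z=\{(x,\xi)\in\Gamma\times S^2:\ (x,\xi-(\xi\cdot n)n)\in\mathcal S\}.
\]

\medskip\noindent\textbf{Step 2.} We prove three properties.
\begin{itemize}
\item[(a)] Outside $\mathcal Z$, $\supp\mu$ is locally invariant under the flow $(x,\xi)\mapsto(x+t\xi,\xi)$.
\item[(b)] If $(x,\eta)\in\mathcal S$, then $|\eta|\le1$.
\item[(c)] If $(x,\xi)\in\mathcal Z$ and $\xi\cdot n\ne0$, then $(x+t\xi,\xi)\in\supp\mu$ for small $t$ with $t\,\xi\cdot n<0$.
\end{itemize}

The field $U=w-h\nabla p$ solves $(-h^2\Delta-1)U=hF$. By \eqref{gradp} it has the same measure as $w$. Its Cauchy data are
\[
U_0:=U|_\Gamma=h\mathsf Rg,\qquad U_1:=h\partial_nU=g+h\Lambda U_0,
\]
where $\mathsf R$ is classical of order one, with principal symbol $g\mapsto(\eta\cdot g)(in-\eta/|\eta|)$. The operators $h\mathsf R$ and $h^2\Lambda\mathsf R$ act on semiclassical measures through their principal symbols. This includes $\eta=0$, because the frequencies $|\eta|\le\delta$ contribute $O(\delta)$. In particular $U_0$ and $U_1$ tend to zero microlocally outside $\mathcal S$.

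We use normal coordinates $(r,x')$, where $r$ is the distance to $\Gamma$, with dual variables $(\varrho,\eta)$. By the equation, $U$ is bounded in $H_h^2$ after any compactly supported tangential cutoff. After such a cutoff, $U-w\to0$ in $H^1_h$ by interpolation.

Let $a$ be a real test function supported near a point outside $\mathcal Z$. We claim that
\begin{equation}\label{transp}
\Big|\int\xi\cdot\nabla_xa\,d\mu\Big|\le C\int|a|\,d\mu.
\end{equation}
In the interior this is the usual commutator identity. Near $\Gamma$, the Malgrange division theorem gives $a=a_0+a_1\varrho$ on $\{|\xi|=1\}$, with compactly supported tangential symbols $a_j$ that vanish near $\{r=0\}\times\mathcal S$. Let $\mathsf Q$ be a formally symmetric quantization of $a_0+a_1\varrho$, and integrate by parts in
\[
h^{-1}\operatorname{Im}\big((-h^2\Delta-1)U,\mathsf QU\big)=\operatorname{Im}(F,\mathsf QU).
\]
The boundary terms are quadratic in $(U_0,U_1)$ and microlocalized outside $\mathcal S$, so they tend to zero. In the limit we obtain \eqref{transp} for $a_0+a_1\varrho$. This is \eqref{transp} for $a$, since $\xi\cdot\nabla_x$ is tangent to $\{|\xi|=1\}$. Gr\"onwall's lemma gives (a).

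Next fix $(x,\eta)\in T^*\Gamma$ with $|\eta|\ne1$. Let $\kappa(r,x',\eta)$ be a smooth local root of $\kappa^2=|\eta|_r^2-1$, and let $b$ be a cutoff near $(0,x,\eta)$. Then $\Psi=\Op(b)(h\partial_r+\Op(\kappa))U$ satisfies
\[
(h\partial_r-\Op(\kappa))\Psi=O(h)\quad\text{in }L^2.
\]
If $|\eta|>1$, take $\kappa>0$. Multiplying by $\overline\Psi$ and using G\aa rding's inequality gives $\|\Psi(0)\|^2_{L^2(\Gamma)}=O(h)$.

If $|\eta|<1$, then $\kappa$ is imaginary, so the functions $r\mapsto\|\Psi(r)\|_{L^2(\Gamma)}$ are bounded in $H^1$. Suppose that the conclusion of (c) fails for one of the two unit vectors $\xi$ above $\eta$. By (a), $\mu$ vanishes over $\Omega$ near $(x,\xi)$. Choose $\kappa$ so that $i\varrho+\kappa$ vanishes on the other sheet of $\{|\xi|=1\}$. If $b$ has small support, then $\Psi\to0$ in $L^2(r>r_1)$ for every $r_1>0$. By equicontinuity, $\Psi(0)\to0$.

In both cases $U_1-\Op(\kappa)U_0\to0$ microlocally near $(x,\eta)$. This expression is obtained from $g$ through the symbol
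\[
g\mapsto g+(|\eta|-\kappa)(\eta\cdot g)(in-\eta/|\eta|).
\]
Since $\kappa\ne|\eta|$, its normal component shows that this symbol is injective on tangent vectors. Thus $(x,\eta)\notin\mathcal S$, which proves (b) and (c).

\medskip\noindent\textbf{Step 3.} Set $\mathcal E=\{(x,\eta)\in T^*\Gamma:n_3(x)=\eta_3=0\}$ and
\[
\mathcal N=\{x\in\Gamma\setminus\mathcal K:\ (x,\eta)\in\mathcal S\text{ for some }\eta\text{ with }|\eta|<1\text{ and }\eta\cdot X(x)=0\}.
\]
We prove the following property.
\begin{itemize}
\item[(d)] If $(x^0,\eta^*)\in\mathcal S\setminus\mathcal E$ and $x^0\notin\mathcal K$, then $\eta^*\cdot X(x^0)=0$ and $\mathcal N$ is uncountable.
\end{itemize}

Near $x^0$ take coordinates $(\sigma,x_3,r)$ such that $\Omega=\{r>0\}$ and $X=\partial_\sigma$ on $\Gamma$. Since $|X|=|\nabla_\Gamma x_3|$, the surface measure is $d\sigma\,dx_3$. The horizontal gradient $\nabla'=(\partial_1,\partial_2)$ involves only $\partial_\sigma$ and $\partial_r$. Let $\mathsf B$ be a semiclassical Fourier multiplier in $(\sigma,x_3)$, whose symbol has small support and equals $1$ near $\eta^*$. We first show that
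\begin{equation}\label{comp}
\mathsf B(a\nabla p)\text{ is precompact in }L^2(r>0)\text{ for every smooth $a$ supported near }x^0.
\end{equation}

By \eqref{third}, the harmonic function $\partial_3p$ tends to zero in $L^2(\Omega)$, so its trace tends to zero in $H^{-1/2}(\Gamma)$. This trace is obtained from $p|_\Gamma$ by an operator with principal symbol $n_3|\eta|+i\eta_3$, which is elliptic outside $\mathcal E$. Let $\mathsf Q$ be a classical operator of order zero, microlocally equal to the identity near $\mathcal E$. We choose it microlocally zero near $(x^0,\eta^*)$ if $\eta^*\ne0$. If $\eta^*=0$, then $n_3(x^0)\ne0$, and we choose it zero near $x^0$.

Recall that $p|_\Gamma$ is bounded in $L^2(\Gamma)$. By ellipticity, $(1-\mathsf Q)p|_\Gamma$ is precompact in $H^{1/2}(\Gamma)$, so its harmonic extension is precompact in $H^1(\Omega)$. The contribution of $\mathsf Qp|_\Gamma$ to \eqref{comp} is $O(h^\infty)$ if $\eta^*\neq0$. If $\eta^*=0$, its harmonic extension is bounded in $H^2$ near $x^0$. As $\mathsf B$ converges strongly, \eqref{comp} follows.

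Since $g$ is tangent and $g_3=o(h)$, we have $g=GX+o(h)$ near $x^0$, with $G$ bounded in $L^2$. Let $\mathcal R\subset\Gamma$ be a small coordinate rectangle around $x^0$. Let $\chi$ be a cutoff in $\R^3$, supported near $x^0$ and equal to $1$ near $\overline{\mathcal R}$. For $\theta_0\in C_c^\infty(\mathcal R)$, apply \eqref{press} with $\theta=\chi\,\mathsf B^\top\theta_0$. We have $\nabla\theta=O(h^{-1})\|\theta_0\|_{L^2}$ in $L^2(\Omega)$ and in $L^2(\Gamma)$. Moreover $f\in H$ is orthogonal to $\nabla\theta$. So \eqref{third} gives
\[
\int_\Gamma G\,\partial_\sigma\theta\,d\sigma\,dx_3=\int_\Omega\big(\nabla'p-(f_1,f_2)\big)\cdot\nabla'\theta+o(1)\|\theta_0\|_{L^2}.
\]
The right side contains no derivative of $\theta_0$ with respect to $x_3$. Put $\widetilde G=\mathsf B(\chi G)$, and note that $\mathsf B(G\partial_\sigma\chi)=O(h^\infty)$ on $\mathcal R$. By \eqref{comp},
\[
\partial_\sigma\widetilde G=k_0+\partial_\sigma k_1\quad\text{in }\mathcal R,\qquad\text{with }k_0,k_1\text{ precompact in }L^2(\mathcal R).
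\]
Integrating in $\sigma$, we get $\widetilde G=G_h(x_3)+G_\infty(\sigma,x_3)+o(1)$ in $L^2(\mathcal R)$, where $G_h\rightharpoonup0$ and $G_\infty$ is independent of $h$. Near $(x^0,\eta^*)$, the trace of the measure of $G$ is therefore
\[
d\sigma\otimes\delta_{\eta\cdot X=0}\otimes\mathsf m+|G_\infty|^2\,d\sigma\,dx_3\otimes\delta_{\eta=0},
\]
where $\mathsf m$ is the trace of the measure of the one-dimensional sequence $G_h$. Hence $\eta^*\cdot X(x^0)=0$.

If $(x^0,\eta^*)$ is in the support of the second term, then $\mathcal N$ has positive area. Otherwise, for some constant $\zeta$, $\mathcal S$ contains $(x,\zeta\nabla_\Gamma x_3)$ for all $x$ in an arc of the level curve through $x^0$. By (b), $\zeta^2(1-n_3^2)\le1$ on this arc. By (G1), $n_3$ is not constant there, so the inequality is strict on a subarc. This subarc lies in $\mathcal N$, and (d) is proved.

\medskip\noindent\textbf{Step 4.} Call \emph{chord} a segment $[x,y]$, $x\ne y$, with a unit vector $\xi\parallel y-x$ such that $(x,\xi)$ and $(y,\xi)$ belong to $\mathcal Z$. Since $\supp\mu$ is compact, (a) shows that each point of $\supp\mu\setminus\mathcal Z$ lies on a chord. If $(x,\xi)\in\mathcal Z$ and $\xi\cdot n\ne0$, then (a) and (c) give two chords ending at $x$, with vectors $\xi$ and $\xi-2(\xi\cdot n)n$.

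So there are two possibilities at an end $x$ of a chord $[x,y]$. Either $n(x)$ is parallel or orthogonal to $y-x$, or there is a chord $[x,x']$, with $x'$ off the line $(xy)$, such that $n(x)$ directs a bisector of the two lines. We call $x'$ an \emph{auxiliary point}. Also, by (d), every $(x,\xi)\in\mathcal Z$ satisfies
\[
\text{(V)}\quad\det(e,n(x),\xi)=0\qquad\text{or}\qquad\text{(H)}\quad n_3(x)=\xi_3=0.
\]
We now count codimensions in order to apply (G2). We choose the positions of the points one after another, and then the normals, so the conditions listed are independent. If two auxiliary points coincide, we count this point once.

\emph{The set $\mathcal N$ is at most countable.} Let $x\in\mathcal N$, and let $P$ be the vertical plane through $x$ parallel to $n(x)$. The two unit vectors above the corresponding $\eta$ are parallel to $P$. They are not both vertical, since their difference is a nonzero multiple of $n(x)$. So there is a nonvertical chord $[x,y]\subset P$, and $x,y$ determine $P$. Add the auxiliary point of $x$, if any. If (V) holds at $y$, add also that of $y$, if any. Each of the $k\le4$ points obtained satisfies two conditions:
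\begin{itemize}
\item The positions determine $n(x)$ up to finitely many choices.
\item If (V) holds at $y$, then $n(y)$ is parallel to $P$, and the positions determine it in the same way. Otherwise $y_3=x_3$ and $n_3(y)=0$.
\item An auxiliary point lies in $P$. If its chord is vertical or horizontal, it lies on a given line. Otherwise (V) holds there, and its normal is parallel to $P$.
\end{itemize}
There are finitely many cases, each of codimension at least $2k$, so the assertion follows from (G2).

By (d), we now know that every $(x,\xi)\in\mathcal Z$ satisfies $x\in\mathcal K$ or (H).

\emph{There are no chords.} A nonhorizontal chord has both ends in $\mathcal K$. If it is vertical, this gives a configuration with $k=2$ and codimension $6$. If not, its reflection at one end is again nonhorizontal. We then get three points of $\mathcal K$ in one vertical plane, with $k=3$ and codimension $7$. Both cases are excluded by (G2).

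Consider a horizontal chord $[x,y]$. Add the auxiliary points, if any, of its ends outside $\mathcal K$. At these ends the normal is horizontal, and so are the reflected chords. The equality $x_3=y_3$ is one condition. The positions determine $n(x)$ and $n(y)$ up to finitely many choices, which gives four more. Each auxiliary point has height $x_3$ and a horizontal or vertical normal, which gives at least two more. The codimension is at least $2k+1$, and (G2) excludes this case too.

It follows that $\supp\mu\subset\mathcal Z$.

\medskip\noindent\textbf{Step 5.} Let $\phi$ be a smooth real function, and let $\chi\in C_c^\infty(\R)$ satisfy $\chi'(0)=1$. Take $Y=\delta\chi(\phi/\delta)\nabla\phi$ in \eqref{stress} and let $\delta\to0$. By dominated convergence,
\begin{equation}\label{tang}
\xi\cdot\nabla\phi=0\qquad\mu\text{-almost everywhere on }\{\phi=0\}.
\end{equation}
With $\phi=x_j-x_j^0$, $j=1,2,3$, we see that $\mu$ does not charge any set $\{x=x^0\}$. So it does not charge $\mathcal K\times S^2$, and (H) holds $\mu$-almost everywhere. Taking for $\phi$ a defining function of $\Gamma$ gives $\xi\cdot n=0$, and thus $\xi=\pm X$, almost everywhere. Now apply \eqref{tang} successively to extensions of $n_3$, $Xn_3$ and $X^2n_3$. We find $Xn_3=X^2n_3=X^3n_3=0$ almost everywhere. By (G1), $\mu=0$, a contradiction.

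\medskip\noindent\textbf{Step 6.} In general, we carry out Steps 1--3 in $\Omega_k$, with its own normal, field $X$, operator $\Lambda$ and local coordinates. Boundary functions are transported to $\Gamma$ by the embeddings. Since the domains converge in $C^\infty$, the elliptic constants are uniform, and the pseudodifferential operators form bounded families with convergent principal symbols. The ellipticity in Step 3 is uniform, for large $k$, on closed cones disjoint from $\mathcal E$.

No rate of convergence is needed, because each identity is written in $\Omega_k$ before passing to the limit. The limit measures live over $\overline\Omega$ and $\Gamma$, and they satisfy \eqref{stress} and (a)--(d). Steps 4 and 5 use nothing else.
\end{proof}

We deduce the observability of the wave system. For self-adjoint operators this step is classical \cite{BZ}; here a weight compensates for the growth of the energy. For $\psi\in\mathcal D(L^\infty)=\bigcap_j\mathcal D(L^j)$, and for $N=2$ or $3$, set
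\[
(\mathcal U\psi)(s)=\big(\partial_s^j\Delta(\mathcal C(s)\psi)_E\big)_{0\le j\le3}.
\]

\begin{proposition}\label{Pwave}
Assume \eqref{cases}. There are $S,C>0$ such that $\|\psi\|\le C\|\mathcal U\psi\|_{L^2((-S,S)\times\Omega)}$ for all $\psi\in\mathcal D(L^\infty)$.
\end{proposition}

\begin{proof}
Let $W=\mathcal C(\cdot)\psi$. If $\dim E=N-1$, the divergence condition and Poincar\'e's inequality give $\|\partial_s^jW\|\le C\|\partial_s^j\Delta W_E\|$. The result follows from the cases $j=0,1$.

In the other case, \eqref{res} and Plancherel's theorem give, for $w\in C_c^\infty(\R;\mathcal D(L))$ and $|b|\le\kappa_0+1$,
\begin{equation}\label{planch}
\int e^{2bs}\big(\|w'\|^2+\|w\|_{H^1}^2\big)ds\le C\int e^{2bs}\Big(\|w''+Lw\|^2+\sum_{j\le3}\|\partial_s^j\Delta w_3\|^2\Big)ds.
\end{equation}
Let $\psi\neq0$, $R\ge2$ and $\phi(s)=-(\kappa_0+1)\sqrt{s^2+R^4}$. By \eqref{energy}, $e^{2\phi}\mathsf E$ attains its maximum at a point $s_0$ with $|s_0|\le(\kappa_0+1)R^2$, and $\mathsf E(0)\le\mathsf E(s_0)$. Put $b=\phi'(s_0)$. Since $|\phi''|\le(\kappa_0+1)R^{-2}$,
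\[
e^{2b(s-s_0)}\mathsf E(s)\le e^{\kappa_0+1}\mathsf E(s_0)\qquad(|s-s_0|\le R).
\]
Also $\mathsf E(s)\ge e^{-2\kappa_0}\mathsf E(s_0)$ for $|s-s_0|\le1$. Apply \eqref{planch} to $w=\chi((s-s_0)/R)W$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-1/2,1/2]$. We obtain
\[
\mathsf E(s_0)\le\frac CR\,\mathsf E(s_0)+C_R\int_{s_0-R}^{s_0+R}\|\mathcal U\psi\|^2ds.
\]
It remains to fix $R$ large.
\end{proof}

\section{The Carleman estimate for the adjoint system}\label{S4}

With $S$ as in Proposition \ref{Pwave}, let $\chi(s)=\exp(-1/(4S^2-s^2))$ for $|s|<2S$, and $\chi=0$ elsewhere.

\begin{theorem}\label{Tcar}
Assume \eqref{cases}. There are $\beta,C>0$, independent of $T\le1$, with the following property. If $\varphi_0\in\mathcal D(L^\infty)$, $\varphi(t)=e^{-tL}\varphi_0$ and $u(s,\cdot,t)=(\mathcal U\varphi(t))(s)$, then
\[
\int_0^T\tau^3\rho^2\|\varphi\|^2dt\le C\int_\R\iint_{\omega_0\times(0,T)}\chi^2\tau^3e^{-2\tau\alpha}|u|^2\,dx\,dt\,ds.
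\]
\end{theorem}

To absorb the boundary terms of Lemma \ref{LFI}, we first trade tangential derivatives for derivatives in $s$.

\begin{lemma}\label{Ltan}
For $\psi\in\mathcal D(L^\infty)$ we have
$\|\nabla_\Gamma(\chi\,\mathcal U\psi)\|_{L^2(\R\times\Gamma)}\le C\|\partial_s(\chi\,\mathcal U\psi)\|_{L^2(\R\times\Gamma)}+C\|\psi\|$.
\end{lemma}

\begin{proof}
Let $W=\mathcal C(\cdot)(L+c)^{-1}\psi$, with pressure $\pi$. Locally in $s$, the pair $(W,\pi)$ is bounded by $C\|\psi\|$ in $L^2_s(H^2\times H^1)$. Flatten the boundary, and let $(\varsigma,\eta)$ be dual to the tangential variables $(s,x')$. We claim that, for some $\delta>0$,
\begin{equation}\label{ell}
\|\mathsf QW\|_{L^2_sH^2}+\|\mathsf Q\pi\|_{L^2_sH^1}\le C_{\mathsf Q}\|\psi\|
\end{equation}
for every classical tangential operator $\mathsf Q$ that is compactly supported in the chart and microsupported in $\{|\varsigma|<\delta|\eta|\}$.

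This is clear for operators of order zero. Let $\mathsf Q$ have order $k\ge1$. Since $\mathsf QW$ vanishes on $\Gamma$, the stationary Stokes estimate gives
\[
\|\mathsf QW\|_{L^2_sH^2}+\|\nabla\mathsf Q\pi\|_{L^2}\le C\|-\Delta\mathsf QW+\nabla\mathsf Q\pi\|_{L^2}+C\|\dv\mathsf QW\|_{L^2_sH^1},
\]
with $C$ independent of $\mathsf Q$. Use the wave system on the right side. The commutators, the lower order terms and $\|\mathsf Q\pi\|_{L^2}$ are bounded by \eqref{ell} for operators of order $k-1$. What remains is
\[
C\|\partial_s^2\mathsf QW\|_{L^2}\le C\delta^2\|\mathsf QW\|_{L^2_sH^2}+C_{\mathsf Q}\|\psi\|.
\]
It is absorbed for a small $\delta$ independent of $k$. This proves \eqref{ell} by induction.

On $\Gamma$ we have $\Delta W=\nabla\pi+\nu^{-1}(B^*\cdot\nabla)W$ and $\partial_n\pi=-\dv_\Gamma\partial_nW$. Moreover $\mathcal C(\cdot)\psi=(c-\partial_s^2)W$. So the trace of $\chi\,\mathcal U\psi$ is obtained from those of $\pi$ and $\partial_nW$ by tangential differential operators. It is therefore bounded by $C\|\psi\|$ in a negative Sobolev space and, by \eqref{ell}, microlocally in $H^1$ where $|\varsigma|<\delta|\eta|$. At the other frequencies $|\eta|\le C|\varsigma|$. A partition of unity by functions of $i\partial_s$ and $\Delta_\Gamma$ gives the result.
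\end{proof}

\begin{proof}[Proof of Theorem \ref{Tcar}]
Since $\Delta L=M\Delta$ and $\mathcal C(s)$ commutes with $L$, the function $u$ solves two equations:
\[
\partial_tu+Mu=0,\qquad\partial_tu=\partial_s^2u.
\]
Denote by $I^2$ and $J^2$ the left and right integrals in the statement. Put $\zeta=\chi\rho u$ and
\[
Z_j=\|\tau^{3/2-j}\partial_s^j\zeta\|_{L^2(\R\times\Sigma)}\quad(j=0,1,2),\qquad Z_*=\|\tau^{-1/2}\partial_t\zeta\|_{L^2(\R\times\Sigma)}.
\]
Apply Lemma \ref{LFI} to $\chi(s)u(s)$ and integrate in $s$. By Proposition \ref{Pwave} and Lemma \ref{Ltan},
\begin{equation}\label{car1}
I+Z_0\le C(J+Z_1+Z_*+\beta^{-1}I).
\end{equation}

The second equation gives
\[
(\partial_t-\partial_s^2)(\tau^{-1/2}\zeta)=O(\tau^{3/2}/\beta)\zeta-\tau^{-1/2}\rho(2\chi'\partial_su+\chi''u).
\]
For every $\delta\in(0,1)$ we have $|\chi'|+|\chi''|\le C_\delta\chi^{1-\delta}$. Hence $|\chi'|+|\chi''|\le C(\tau^{1/4}\chi+\tau^{-9})$, and
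\[
\rho|2\chi'\partial_su+\chi''u|\le C\big(\tau^{1/4}|\partial_s\zeta|+\tau^{1/2}|\zeta|+\tau^{-8}\rho(|u|+|\partial_su|)1_{|s|<2S}\big).
\]
For $|s|<2S$, the traces of $u$ and $\partial_su$ are bounded in $L^2(\Gamma)$ by $C\|(L+c)^4\varphi(t)\|$. Apply maximal regularity to $\tau^{-2j}\rho(L+c)^{j-1}\varphi$ for $j=1,\dots,4$. As $|(\tau^{-2j}\rho)'|\le C\tau^{2-2j}\rho$, we get
\[
\|\tau^{-8}\rho(L+c)^4\varphi\|_{L^2(Q)}\le C\|\rho\varphi\|_{L^2(Q)}\le C\beta^{-3/2}I.
\]
The functions $\partial_t(\tau^{-1/2}\zeta)$ and $\partial_s^2(\tau^{-1/2}\zeta)$ are orthogonal for the real scalar product of $L^2(\R\times\Sigma)$. Therefore
\[
Z_2+Z_*\le C\beta^{-1/2}(Z_0+Z_1+I).
\]
Since $Z_1^2\le Z_0Z_2$, it follows that $Z_1+Z_*\le C\beta^{-1/4}(Z_0+I)$ for large $\beta$. Inserting this in \eqref{car1} and fixing $\beta$ large, we obtain $I\le CJ$.
\end{proof}

\section{Proof of the main results}\label{S5}

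\subsection{Final state observability}

\begin{lemma}\label{Lobs}
(i) Under the hypotheses of Theorem \ref{T2}, \eqref{obs} holds for all $T\le1$ and $\varphi_0\in\mathcal H$.

(ii) Assume \eqref{casc}. In every smooth domain, for every ball $\omega_0\Subset\Omega$ and every integer $j\ge0$,
\[
\|\varphi(T)\|\le C_je^{C_j/T}\|\nabla\varphi^{(1)}+(\nabla\varphi^{(1)})^\top\|_{H^{-j}(\omega_0\times(0,T))}\qquad(T\le1,\ \varphi_0\in\mathcal H).
\]
\end{lemma}

\begin{proof}
We first quantify the analyticity of $\varphi$. For $t\in(T/4,2T)$ and $k\ge0$, the function
\[
\Theta(\sigma,x)=\Delta\sum_{l\ge0}\frac{\sigma^{2l}}{(2l)!}L^{l+k}\varphi(t)
\]
solves the elliptic system with constant coefficients $\partial_\sigma^2\Theta=M\Theta$. By \eqref{anal}, its norm in $L^2((-1,1)\times\Omega)$ is at most $C^{k+1}k!\,T^{-k}e^{C/T}\|\varphi_0\|$. Use the interior analytic estimates for this system, and then those for the Laplacian. Near $\overline{\omega_0}$ we obtain
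\begin{equation}\label{an2}
|\partial_t^k\partial_x^\gamma\varphi|\le C^{1+k+|\gamma|}k!\,\gamma!\,T^{-k}e^{C/T}\|\varphi_0\|.
\end{equation}
Lemma \ref{LV}, in the variables $(x,t/T)$, now gives on $\omega_0\times[T/2,T]$
\begin{equation}\label{small}
|\partial_t^k\partial_x^\gamma D^\top\varphi_E|\le C^{1+k+|\gamma|}k!\,\gamma!\,T^{-k}e^{C/T}\mathsf N,\qquad\mathsf N=\|\varphi_0\|^{1-\vartheta}\|D^\top\varphi_E\|^\vartheta_{L^2(\omega\times(0,T))}.
\end{equation}

Next we recover the unobserved systems. The function $w=\Delta\varphi_E$ solves $\partial_tw+Mw=0$. Under \eqref{casc}, the $i$-th equation expresses $w^{(i+1)}$ through derivatives of $w^{(1)},\dots,w^{(i)}$; in this case we put $q=1$. Under \eqref{kal}, let $q$ be the greatest common divisor of the $m\times m$ minors of the Kalman matrix, seen as polynomials in $\gamma$. It vanishes at no Stokes eigenvalue. We then apply Cramer's rule and B\'ezout's identity to the relations $D^\top M^lw=(-\partial_t)^lD^\top w$, $l<m$.

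In both cases $\widetilde\varphi=q(\mathcal A_0)\varphi$ solves $\widetilde\varphi'+L\widetilde\varphi=0$ for $t>0$, and
\[
\|\varphi(T)\|\le C\|\widetilde\varphi(T)\|,\qquad\Delta\widetilde\varphi_E=q(-\Delta)w=\mathcal Q(\partial_t,\nabla)D^\top\Delta\varphi_E
\]
for a fixed polynomial matrix $\mathcal Q$. By \eqref{anal}, $\mathcal C(s)\widetilde\varphi(t)=\sum_ks^{2k}\partial_t^k\widetilde\varphi(t)/(2k)!$. Summing \eqref{small}, we find $|\mathcal U\widetilde\varphi(t)|\le Ce^{C/T}\mathsf N$ for $|s|\le2S$, $x\in\omega_0$ and $t\in[T/2,T]$. Theorem \ref{Tcar} on the interval $(T/2,T)$ and the boundedness of the semigroup yield
\begin{equation}\label{hold}
\|\varphi(T)\|\le Ce^{C/T}\|\varphi_0\|^{1-\vartheta}\|D^\top\varphi_E\|^\vartheta_{L^2(\omega\times(0,T))}.
\end{equation}

Let $a>0$, and let $\mathsf M$ be the maximum of $e^{-a/t}\|\varphi(t)\|$ on $(0,T]$, attained at $t_*$. Apply \eqref{hold} on $((1-\vartheta/2)t_*,t_*)$:
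\[
\mathsf M\le C\exp\Big(\frac1{t_*}\Big[\frac{2C}\vartheta-a+a\,\frac{1-\vartheta}{1-\vartheta/2}\Big]\Big)\mathsf M^{1-\vartheta}\|D^\top\varphi_E\|^\vartheta_{L^2(\omega\times(0,T))}.
\]
The bracket is negative for a large $a$ independent of $T$. This proves (i).

For (ii), take any $E$ of dimension $N-1$, and apply Lemma \ref{LV} to $f=\nabla\varphi^{(1)}+(\nabla\varphi^{(1)})^\top$. This suffices for the argument above, because $\dv f=\Delta\varphi^{(1)}$. Let $\varkappa$ be a fixed nonzero cutoff in the variables $(x,t/T)$, supported in $\omega_0\times(T/2,T)$. By \eqref{an2},
\[
\|\varkappa f\|_{L^2}^2\le\|f\|_{H^{-j}}\|\varkappa^2f\|_{H^j}\le Ce^{C/T}\|\varphi_0\|\,\|f\|_{H^{-j}}.
\]
So \eqref{hold} holds with the observation $\|f\|_{H^{-j}(\omega_0\times(0,T))}$ and another exponent. This norm decreases when the time interval is restricted, and we conclude as before.
\end{proof}

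\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

By Proposition \ref{Pgen} and Theorem \ref{Tres}, $\mathcal G$ is residual, and $\mathcal O$ is open and contains $\mathcal G$. The linear system reads $y'+L^*y=\mathcal Bv$, where $\mathcal B$ is bounded and $\mathcal B^*\varphi=D^\top\varphi_E|_\omega$. By duality \cite[Section 11.2]{TW}, Lemma \ref{Lobs}(i) gives \eqref{concl} for $T\le1$. For $T>1$ we extend the control by zero. This proves Theorem \ref{T2}, and Theorem \ref{T1} with it. \qed

\subsection{Proof of Theorem \ref{T3}}

Let $\mathcal X=L^2(0,T;\mathcal D(L))\cap H^1(0,T;\mathcal H)\cap C([0,T];\mathcal V)$. The main step is the following one.

\begin{lemma}\label{Lstep}
Under the hypotheses of Theorem \ref{T3}, there is $K>0$ such that, if $T\le1$ and $\|y_0\|_{\mathcal V}\le e^{-K/T}$, some control $v$ parallel to $e$ gives a strong solution with
\[
\|y(T)\|_{\mathcal V}\le e^{K/T}\|y_0\|_{\mathcal V}^{9/8},\qquad\|y\|_{\mathcal X}+\|v\|_{L^\infty}\le e^{K/T}\|y_0\|_{\mathcal V}^{1/4}.
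\]
\end{lemma}

\begin{proof}
Assume $y_0\ne0$ and take $\omega_0\Subset\omega$. We use Lemma \ref{Lobs}(ii), with $j$ large, and duality. They give a symmetric matrix field $R$, supported in $\overline{\omega_0}\times[T/4,T/2]$, such that the force $\dv R$ in the first equation steers the linear system from $y_0$ to $0$. Moreover
\[
\|R\|_{C^{2m+4}}\le\delta:=Ce^{C/T}\|y_0\|_{\mathcal V}.
\]
Below, the constants in $O(\cdot)$ may contain fixed powers of $1/T$.

Every unit vector $b$ with $0<|b\cdot e|<1$ is parallel to $e-(e\cdot k)k$, where $k$ is the unit vector along $e-(e\cdot b)b$. Take finitely many orthonormal bases made of such vectors $b$, whose tensor squares span the symmetric matrices. We obtain pairwise noncollinear unit vectors $k_l$ with the following property: if $\zeta_l=e-(e\cdot k_l)k_l$, the $\zeta_l\otimes\zeta_l$ span the symmetric matrices, and $\mathrm{Id}$ is a combination of them with positive coefficients.

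Let $\varkappa\in C_c^\infty(\omega\times(0,3T/4))$ be a fixed function of $(x,t/T)$, equal to $1$ on $\overline{\omega_0}\times[T/4,T/2]$. For a large fixed $C_0$, the coefficients of $C_0\delta\,\mathrm{Id}-R$ on the $\zeta_l\otimes\zeta_l$ can be chosen affine in $R$ and comparable to $\delta$. Taking square roots and multiplying by $\varkappa$, we get functions $\alpha_l$ with
\[
\frac12\sum_l\alpha_l^2\,\zeta_l\otimes\zeta_l=C_0\delta\varkappa^2\,\mathrm{Id}-R,\qquad\|\alpha_l\|_{C^{2m+4}}=O(\delta^{1/2}).
\]

Set $a_{1,0}=1$, and define scalar differential operators by $P_m=1$ and
\[
a_{i,i-1}P_{i-1}=(\partial_t-\nu_i\Delta)P_i-\sum_{j\ge i}(B_{i,j}\cdot\nabla+a_{i,j})P_j\qquad(i=m,\dots,1).
\]
Then $P_i=c_i(-\Delta)^{m-i}$ plus terms of lower order, with $c_i\ne0$. For $\lambda\ge1$ put
\[
\Theta=c_1^{-1}\lambda^{-2m}\sum_l\alpha_l\cos(\lambda k_l\cdot x),\qquad w^{(i)}=(\nabla\partial_3-e\Delta)P_i\Theta,\qquad v=-e\,\Delta P_0\Theta.
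\]
The fields $w^{(i)}$ are divergence-free and supported in $\supp\varkappa$. By construction $w$ solves the linear system with the control $v$, the term $\nabla\partial_3P_0\Theta$ being a pressure. We have $\|w\|_{\mathcal X}+\|v\|_{L^\infty}=O(\delta^{1/2}\lambda^2)$ and, uniformly,
\[
w^{(1)}=\sum_l\alpha_l\zeta_l\cos(\lambda k_l\cdot x)+O(\delta^{1/2}\lambda^{-1}),\qquad w^{(i)}=O(\delta^{1/2}\lambda^{-2})\quad(i\ge2).
\]

Let $y^1$ solve the linear system with datum $y_0$ and forces $-\dv(w^{(i)}\otimes w^{(i)})$. Then $\|y^1\|_{\mathcal X}=O(\delta\lambda)$. Up to a gradient, these forces equal $(\dv R,0,\dots,0)$ plus an error supported in $t\le3T/4$. One integration by parts in the oscillating terms shows that this error is $O(\delta/\lambda)$ in $L^\infty(0,T;\mathcal D(L)')$. By the choice of $R$ and the smoothing of the semigroup, $\|y^1(T)\|_{\mathcal V}=O(\delta/\lambda)$.

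Take $\lambda=\delta^{-1/8}$ and look for the solution in the form $y=w+y^1+y^2$. Then $y^2$ has zero datum and solves the linear system with the force $(w\cdot\nabla)w-(y\cdot\nabla)y$. We have $\|(a\cdot\nabla)b\|_{L^2(Q)}\le C\|a\|_{\mathcal X}\|b\|_{\mathcal X}$, and $\|w+y^1\|_{\mathcal X}=O(\delta^{1/4})$ is small if $K$ is large. The contraction principle gives $y^2$, with $\|y^2\|_{\mathcal X}=O(\delta^{3/2}\lambda^3)=O(\delta^{9/8})$. Since $w(T)=0$ and $\delta/\lambda=\delta^{9/8}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Split $[0,T)$ into consecutive intervals $[t_k,t_{k+1})$ of lengths $T_k=\frac1{10}(\frac9{10})^kT$, $k\ge0$, and let $a=72K$. If $\|y(t_k)\|_{\mathcal V}\le e^{-a/T_k}$, Lemma \ref{Lstep} on the $k$-th interval gives
\[
\|y(t_{k+1})\|_{\mathcal V}\le e^{(K-9a/8)/T_k}=e^{-a/T_{k+1}}.
\]
On this interval the norms of the solution and of the control are at most $e^{-17K/T_k}$. The induction starts if $\|y_0\|_{\mathcal V}\le e^{-10a/T}$. The bounds are summable, so the concatenated control is bounded, the solution belongs to $\mathcal X$, and $y(T)=0$.
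\end{proof}

\end{document}
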